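\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bG}{\mathbf G}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}

\title[An explicit Selberg theorem for thin groups]{An explicit Selberg theorem for thin subgroups of $\SL_2(\Z)$ at almost all levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

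\begin{document}

\begin{abstract}
Let $\G<\SL_2(\Z)$ be convex cocompact, with any critical exponent $\delta>0$. We prove that for all square-free $q$ outside a polynomially sparse set, the new resonances of bounded height of the congruence cover of level $q$ satisfy $\Re s\le \frac{11}{12}\delta+\e$. Likewise, any two free generators give Cayley graphs of $\SL_2(\mathbb F_p)$ with nontrivial eigenvalues at most $3.84$ for almost all $p$. Both results come from a sharp mean value theorem for the distribution of balls of $\G$ in congruence classes. Its proof uses auxiliary polynomials and a new zero estimate for free subgroups of $\SL_2$, and no sum-product theory.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{An explicit resonance free region}
Throughout, $\G<\SL_2(\Z)$ is a free group of finite rank $k\ge2$, and $q$ is a square-free integer. Put $G_q=\SL_2(\Z/q\Z)$, and let $\G(q)$ be the kernel of the reduction map $\G\to G_q$. By strong approximation, this map is onto for all $q$ coprime to a suitable integer $q_0$.

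Suppose that $\G$ is convex cocompact, with critical exponent $\delta$, and write $X(q)=\G(q)\backslash\bH^2$. The resonances of $X(q)$ are the poles of the meromorphically continued resolvent $(\Delta-s(1-s))^{-1}$. The rightmost one is $s=\delta$. We call a resonance {\it new} if it is not accounted for, with multiplicity, by the surfaces $X(d)$ with $d$ a proper divisor of $q$; see Section \ref{s:zeta}.

Oh and Winter \cite{OW}, building on Bourgain, Gamburd and Sarnak \cite{BGS2}, proved that $\delta$ is the only resonance in a half plane $\Re s>\delta-\e(\G)$ which does not depend on $q$. This is a qualitative analogue of Selberg's $\frac3{16}$ theorem. Selberg's theorem, however, comes with a number. Our aim is to provide such a number for every $\G$, however thin, at the price of excluding a sparse set of levels.

We say that a property holds for {\it almost all} $q$ if, for some $\eta>0$, it fails for only $O(Q^{1-\eta})$ square-free integers $q\le Q$. It then also holds for all primes outside a set of relative density zero.

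\begin{thm}\label{main}
Let $\G$ be convex cocompact and let $\e>0$. For almost all $q$ coprime to $q_0$, every new resonance $s$ of $X(q)$ satisfies
\[
\Re s\le \Big(\frac{11}{12}+\e\Big)\delta+\frac{\delta}{3}\cdot\frac{\log(1+|\Im s|)}{\log q}.
\]
\end{thm}

The eigenvalues of $\Delta$ below $\frac14$ are the numbers $s(1-s)$ with $s>\frac12$ a resonance. In a range of $\delta$ we therefore obtain the full analogue of Selberg's eigenvalue conjecture at almost all levels.

\begin{cor}
If $\G$ is convex cocompact and $\frac12<\delta<\frac6{11}$, then for almost all $q$ coprime to $q_0$ the surface $X(q)$ has no new eigenvalue below $\frac14$.
\end{cor}

Earlier bounds of comparable quality need a thick limit set. Gamburd \cite{Ga} showed that new eigenvalues at large prime level have $s\le\frac56+\e$, which gives a gap when $\delta>\frac56$. Calder\'on and Magee \cite{CM} obtained $s\le\frac\delta6+\frac23+\e$ for $\delta>\frac45$. Assuming the generalized Riemann hypothesis and $\delta>\frac34$, Soares \cite{So} found an explicit gap for the Hecke covers at almost all prime levels. See also \cite{Lu} for density estimates. For small $\delta$ the known gaps rest on the method of Bourgain and Gamburd \cite{BG}. Its explicit form \cite{Ko} gives extremely small constants, which deteriorate as the generators grow. For most primes, Breuillard and Gamburd \cite{BrG} and Becker and Breuillard \cite{BB} removed the dependence on the generators, with an unspecified constant.

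At prime levels we can bound the number of exceptions explicitly.

\begin{thm}\label{density}
Let $\G$ be convex cocompact, let $\frac{11}{12}\delta<\sigma\le\delta$, and let $H,\e>0$. The number of primes $p\le Q$ for which $X(p)$ has a new resonance with $\Re s\ge\sigma$ and $|\Im s|\le H$ is
\[
O\big(Q^{\frac{2\delta}{12\sigma-9\delta}+\e}\big).
\]
\end{thm}

The same method applies to Cayley graphs. Here $\G$ may contain parabolic elements.

\begin{thm}\label{cayley}
Let $g_1,\dots,g_k$ be a free basis of $\G$, let $d=2k-1$, and let $\e>0$. For almost all primes $p$, every nontrivial adjacency eigenvalue $\lambda$ of the Cayley graph of $G_p$ with respect to $g_1^{\pm1},\dots,g_k^{\pm1}$ satisfies
\[
|\lambda|\le d^{11/12}+d^{1/12}+\e .
\]
\end{thm}

For $k=2$ the graphs are $4$-regular and the bound gives $|\lambda|\le3.84$, whatever the size of the generators.

\begin{rmk}
\begin{enumerate}
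\item We do not show that the exceptional set of levels is finite. Also, Theorem \ref{main} gives no information for $|\Im s|\ge q^{1/4}$, so it does not yield an explicit half plane or mixing rate. In these two respects it does not supersede \cite{OW}.
\item For prime $q$, the new resonances are all those not inherited from $X(1)$. For composite $q$, note that the reciprocals of the exceptional levels have a finite sum. Hence, after enlarging $q_0$, all but an arbitrarily small proportion of the levels have no exceptional divisor.
\item The groups in \cite{OW} have the form $\pm\G$. Their congruence covers are quotients of ours, so our results apply to them.
\end{enumerate}
\end{rmk}

\subsection{Balls in congruence classes}
Let $\ell$ be either the word length, with $\delta=\log(2k-1)$, or, if $\G$ is convex cocompact, the displacement $\ell(\g)=d(i,\g i)$, with $\delta$ the critical exponent. The ball $B_R=\{\g\in\G:\ell(\g)\le R\}$ has $\asymp e^{\delta R}$ elements. Set
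\[
m_q(x)=\#\{\g\in B_R:\g\equiv x \bmod q\},\qquad M_R(q)=\sum_{x\in G_q}m_q(x)^{4/3}.
\]
The theorems above are deduced from the following estimate.

\begin{thm}\label{mean}
Let $\e>0$. For almost all $q$ and all $R\ge0$,
\[
M_R(q)\ll q^{\e}\Big(\frac{N^{4/3}}{q}+N\Big),\qquad\text{where } N=e^{\delta R}.
\]
\end{thm}

Apart from the factor $q^\e$ this is best possible. Indeed $M_R(q)\ge\#B_R$, and $M_R(q)\ge(\#B_R)^{4/3}/q$ by H\"older's inequality. The corresponding statement for $\sum m_q(x)^2$ would be the counting conjecture of Sarnak and Xue \cite{SX} for thin groups. It would replace $\frac{11}{12}$ by $\frac56$, and we do not prove it. The exponent $\frac43$ is enough for the thin analogue of Sarnak's optimal lifting theorem \cite{Sa}.

\begin{cor}\label{lift}
Let $\G$ be convex cocompact and let $\e>0$. There is $\eta>0$ such that for almost all $q$ coprime to $q_0$, all but $O(q^{3-\eta})$ elements of $G_q$ lift to some $\g\in\G$ with $\|\g\|\le q^{\frac3{2\delta}+\e}$.
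\end{cor}

The exponent $\frac{3}{2\delta}$ cannot be lowered, because $\G$ has $\asymp T^{2\delta}$ elements of norm at most $T$.

\subsection{On the proof of the main theorems}
Two distinct elements of $B_R$ are congruent modulo only $O(R)$ primes. Averaging over primes of size $Q$, one sees that $B_R$ nearly injects into $G_p$ while $N\le Q^{1-\e}$. This familiar argument is used, for instance, in \cite{EV}. But $G_p$ has about $Q^3$ elements, and the multiplicity argument of \cite{SX} gives a gap only once more than $Q^2$ classes are occupied.

We reach $Q^3$ as follows. Suppose that a typical element of $B_R$ shares its class with $m$ others, for most primes $p$ of size $Q$. By Siegel's lemma there is an integer polynomial $F$ of degree about $(N/m)^{1/3}$ which vanishes modulo each $p$ on all these classes. If $N\le Q^3$, then the integers $F(\g)$ are too small to have so many prime factors, and so they vanish. Thus much of $B_R$ lies on a surface of degree well below the generic value $N^{1/3}$. This step is modelled on the inverse sieve theorems of Helfgott and Venkatesh \cite{HV} and Walsh \cite{Wa}, and on the solution of the joints problem \cite{GK}.

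To finish we must show that no such surface exists.

\begin{thm}\label{zero0}
There is $K>0$ such that a surface of degree $D$ in $\SL_2(\C)$ contains at most $(R+2)^KD^{3/4}N^{3/4}$ elements of $B_R$.
\end{thm}

This is nontrivial up to $D=N^{1/3-\e}$, which is the optimal range. Zero estimates on group varieties \cite{MW,Ph}, like the inequality of Larsen and Pink \cite{LP}, compare a set with a product of several copies of it. In a free group this loses a power of $N$. We avoid the loss by deleting letters from the left of a word until the dimension is forced to drop. The cost of the deleted letters is recovered from the non-amenability of the action of $\G$ on subvarieties.

Section \ref{s:prelim} contains preliminaries, Section \ref{s:zero} the zero estimate, and Section \ref{s:mean} the proof of Theorem \ref{mean}. The applications are in Sections \ref{s:cayley} and \ref{s:zeta}. Expansion in $G_q$ is used only for Corollary \ref{lift}.

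\section{Lengths, suffixes and subvarieties}\label{s:prelim}

\subsection{Length functions}
Fix a free basis of $\G$, and let $|\g|$ be the word length. In the convex cocompact case we take a Schottky basis, which exists by \cite{Bu}. We use only the following properties of $\ell$, for some constant $C\ge1$:
\begin{itemize}
\item[(L1)] $C^{-1}|\g|-C\le\ell(\g)\le C|\g|$;
\item[(L2)] $|\ell(aw)-\ell(a)-\ell(w)|\le C$ whenever $|aw|=|a|+|w|$;
\item[(L3)] $\#B_R\le Ce^{\delta R}$ for $R\ge0$.
\end{itemize}
They are clear for the word length. For the displacement, (L1) and (L2) hold because the orbit map embeds the Cayley tree quasi-isometrically in $\bH^2$, and (L3) is in \cite{Su}.

We always write $N=e^{\delta R}$. The notation $x\lesssim y$ means $x\le(R+2)^Ky$, with $K$ depending only on $\G$ and $\ell$. In particular it absorbs constants. By (L1), the entries of any $\g\in B_R$ are at most $e^{C_0(R+2)}$ in absolute value, for some constant $C_0$.

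\subsection{Cutting words}
For an integer $t\ge0$, let $w_t(\g)$ be the longest suffix of the reduced word $\g$ which lies in $B_t$ together with all its own suffixes. Write
\[
\g=a_t(\g)\,w_t(\g).
\]
Given $R$, put $T=\lceil R+C\rceil$, and for $0\le t\le T$ put
\[
\cA_t=B_{T-t+2C},\qquad U_t=e^{\delta(T-t)} .
\]
Thus $\#\cA_t\ll U_t$ and $e^{\delta t}\asymp N/U_t$.

\begin{lem}\label{cut}
Let $\g\in B_R$.
\begin{enumerate}
\item We have $w_T(\g)=\g$, and $a_t(\g)\in\cA_t$ for $0\le t\le T$.
\item The word $w_t(\g)$ determines $w_{t-1}(\g)$. Given $w_{t-1}(\g)$, there are at most $b_0=\#B_{3C+1}$ possibilities for $w_t(\g)$.
\end{enumerate}
\end{lem}

\begin{proof}
By (L2) all suffixes of $\g$ lie in $B_{R+C}$, so $w_T(\g)=\g$. If $w_t(\g)\ne\g$, then the next longer suffix has length greater than $t$, so $\ell(w_t(\g))\ge t-2C$. By (L2) we get $\ell(a_t(\g))\le R-t+3C$, which proves (1). Next, $w_{t-1}(\g)=w_{t-1}(w_t(\g))$. If $w_t(\g)=b\,w_{t-1}(\g)$ with $b\ne e$, then $\ell(w_{t-1}(\g))\ge t-1-2C$, and hence $\ell(b)\le3C+1$.
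\end{proof}

\subsection{Subvarieties}
Let $\bG=\SL_2(\C)\subset\C^4$. To handle composite levels we work with several copies of $\bG$. Let $Y$ be a finite set with a left $\G$-action and a base point $y_0$. Then $\G$ acts on $\bG\times Y$ by $a(g,y)=(ag,ay)$, and
\[
\iota(\g)=(\g,\g y_0)
\]
is an equivariant injection of $\G$. No constant below depends on $Y$.

A {\it curve} or {\it surface} is a Zariski closed subset $V\subset\bG\times Y$ of pure dimension $1$ or $2$. Let $V_y$ be its fibre over $y$, and let $\deg V_y$ be the sum of the degrees of the irreducible components of $V_y$. The {\it degree} of $V$ is $\sum_y\deg V_y$, and its {\it width} is $\max_y\deg V_y$. Both are invariant under $\G$, which acts linearly on $\C^4$.

In each fibre we have B\'ezout's inequality $\deg(V\cap V')\le\deg V\cdot\deg V'$ \cite{He}. Since $\bG$ is a smooth threefold, two surfaces with no common component meet in a curve, possibly empty.

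\begin{lem}\label{haag}
Let $V$ be a curve or a surface of degree $\Delta$. For an irreducible $W\subset\bG\times Y$ with $\dim W=\dim V$, put
\[
n_t(W)=\#\{a\in\cA_t:aW\subset V\}.
\]
Then $\sum_W n_t(W)^2\deg W\lesssim U_t\Delta$.
\end{lem}

\begin{proof}
Let $\mathcal O$ be a $\G$-orbit of such varieties $W$. The stabilizer of $W$ lies in an algebraic subgroup of $\bG$ of dimension at most $\dim W\le2$. It is therefore virtually solvable, hence amenable. It follows that $\ell^2(\mathcal O)$ is weakly contained in the regular representation of $\G$.

Haagerup's inequality \cite[Lemma 1.4]{Ha} states that convolution by a function $f$ supported on words of length $n$ has norm at most $(n+1)\|f\|_2$ on $\ell^2(\G)$. The elements of $\cA_t$ have word length $O(T)$. So $\sum_{a\in\cA_t}a^{-1}$ has norm $\lesssim U_t^{1/2}$ on $\ell^2(\mathcal O)$.

Now $aW\subset V$ exactly when $aW$ is a component of $V$. Thus $n_t|_{\mathcal O}$ is the image, under this operator, of the indicator function of the components of $V$ that lie in $\mathcal O$. The degree is constant on $\mathcal O$. Multiplying by it and summing over the orbits gives the lemma.
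\end{proof}

\section{The zero estimate}\label{s:zero}

This section proves the following result. Theorem \ref{zero0} is the case in which $Y$ is a point.

\begin{thm}\label{zero}
Let $Z\subset\bG\times Y$ be a surface of degree at most $\Delta$ and width at most $D$. If $A\subset B_R$ and $\iota(A)\subset Z$, then
\[
(\#A)^4\lesssim\Delta D^2N^3 .
\]
\end{thm}

We pass from surfaces to curves and from curves to points. The same stopping time argument serves for both steps.

\subsection{The stopping time}

\begin{lem}\label{stop}
Let $V$ be a curve or a surface of degree at most $\Delta$, and let $A\subset B_R$ be non-empty with $\iota(A)\subset V$. Then either $(\#A)^2\lesssim N\Delta$, or the following holds. There are $t\in\{0,\dots,T\}$, a number $r\ge1$, a set $A'\subset B_t$, and a set $\cW$ of irreducible varieties of dimension $\dim V$ such that, with $\kappa=U_t/r$:
\begin{enumerate}
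\item $\#A'\gtrsim\#A/r$ and $1\ll\kappa\lesssim N/\#A$;
\item $n_t(W)\gtrsim r$ for all $W\in\cW$, and $\sum_{W\in\cW}\deg W\lesssim\kappa\Delta/r$;
\item for each $w\in A'$ there is $W\in\cW$ containing $\iota(w)$ such that at least $r/2$ elements $a\in\cA_t$ satisfy both $a\iota(w)\in V$ and $aW\not\subset V$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\g\in A$ and $0\le t\le T$, define
\[
\mathcal C_t(\g)=\{a_t(\g'):\g'\in A,\ w_t(\g')=w_t(\g)\}\subset\cA_t,\qquad r_t(\g)=\#\mathcal C_t(\g).
\]
So $r_t(\g)$ is the size of the class of $\g$ when $A$ is partitioned according to $w_t$. By Lemma \ref{cut}, each class at level $t-1$ splits into at most $b_0$ classes at level $t$. Hence, for a given $t$, at most $\#A/(2T)$ elements satisfy $r_{t-1}(\g)>2b_0T\,r_t(\g)$. It follows that the set $A_1$ of those $\g\in A$ with
\begin{equation}\label{regular}
r_{t-1}(\g)\le2b_0T\,r_t(\g)\quad\text{for all }1\le t\le T
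\end{equation}
has at least $\#A/2$ elements.

For $\g\in A_1$ choose a component $V(\g)$ of $V$ through $\iota(\g)$, and set
\[
W_t(\g)=a_t(\g)^{-1}V(\g).
\]
This variety contains $\iota(w_t(\g))$. Call $t$ {\it stable} for $\g$ if $aW_t(\g)\subset V$ for at least half of the $a\in\mathcal C_t(\g)$. The level $T$ is stable, since $\mathcal C_T(\g)=\{e\}$.

We claim that if $t+1$ is stable for $\g$, then
\begin{equation}\label{rich}
n_t(W_t(\g))\ge\tfrac12r_{t+1}(\g)\gtrsim r_t(\g).
\end{equation}
Write $w_{t+1}(\g)=b\,w_t(\g)$, so that $W_{t+1}(\g)=bW_t(\g)$. If $a\in\mathcal C_{t+1}(\g)$, then $ab\in\mathcal C_t(\g)\subset\cA_t$ and $abW_t(\g)=aW_{t+1}(\g)$. This gives the first inequality, and the second is \eqref{regular}.

Suppose that every level is stable for $\g$. Then $n_0(W_0(\g))\ge r_0(\g)/2$, so Lemma \ref{haag} gives $r_0(\g)^2\lesssim N\Delta$. As $w_0$ takes $O(1)$ values, the number of such $\g$ is $\lesssim(N\Delta)^{1/2}$. If they make up at least half of $A_1$, the first alternative holds.

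Otherwise, attach to each remaining $\g$ its largest unstable level. By the pigeonhole principle there are $t<T$, a power of two $r$, and a set $A_2\subset A_1$ with $\#A_2\gtrsim\#A$, such that every $\g\in A_2$ has largest unstable level $t$ and satisfies $r\le r_t(\g)<2r$. Put
\[
A'=\{w_t(\g):\g\in A_2\},\qquad\cW=\{W_t(\g):\g\in A_2\}.
\]
Then $\#A'\ge\#A_2/(2r)$. We also have $r\le\#\cA_t\ll U_t$ and $\#A'\le\#B_t\ll N/U_t$, and (1) follows. Statement (2) follows from \eqref{rich} and Lemma \ref{haag}. Finally, $a\iota(w_t(\g))\in V$ for every $a\in\mathcal C_t(\g)$, so (3) expresses that $t$ is unstable.
\end{proof}

\subsection{Curves}

\begin{prop}\label{curve}
Let $Z_1,Z_2$ be surfaces of width at most $D$ with no common component, and suppose that $V=Z_1\cap Z_2$ has degree at most $\Delta$. If $A\subset B_R$ and $\iota(A)\subset V$, then
\[
(\#A)^3\lesssim\Delta DN^2.
\]
\end{prop}

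\begin{proof}
We may assume that $A$ is non-empty, and apply Lemma \ref{stop}. In the first alternative the bound follows from $\#A\ll N$.

In the second, count the triples $(w,W,a)\in A'\times\cW\times\cA_t$ with $\iota(w)\in W$, $a\iota(w)\in V$ and $aW\not\subset V$. By (3) there are at least $\frac r2\#A'\gtrsim\#A$ of them. On the other hand, fix $W$ and $a$ with $aW\not\subset V$. The irreducible curve $aW$ is not contained in one of the $Z_i$, so it meets $V$ in at most $D\deg W$ points. Therefore
\[
\#A\lesssim U_tD\sum_{W\in\cW}\deg W\lesssim\kappa^2\Delta D\lesssim\Big(\frac N{\#A}\Big)^2\Delta D. \qedhere
\]
\end{proof}

\subsection{Surfaces}

\begin{proof}[Proof of Theorem \ref{zero}]
Assume that $A$ is non-empty, and apply Lemma \ref{stop} to $V=Z$. The first alternative again suffices, so assume the second.

Choose $j=\lceil\#\cA_t/r\rceil\ll\kappa$ elements $a_1,\dots,a_j\in\cA_t$ independently and uniformly at random. Colour each member of $\cW$ and each component of each $a^{-1}Z$, $a\in\cA_t$, red or blue by independent fair coins, with one coin for each distinct variety. Let $Z_1$ be the union of the red members of $\cW$. Let $Z_2$ be the union of the blue components of $a_1^{-1}Z,\dots,a_j^{-1}Z$. These two surfaces have no common component.

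Let $w\in A'$, and let $W$ be as in (3). With probability at least $1-e^{-1/2}$, some $a_i$ satisfies $a_i\iota(w)\in Z$ and $a_iW\not\subset Z$. In that case $\iota(w)$ lies on a component $W'\ne W$ of $a_i^{-1}Z$. With conditional probability $\frac14$, the variety $W$ is red and $W'$ is blue. We may therefore fix the random choices so that
\[
A''=\{w\in A':\iota(w)\in Z_1\cap Z_2\}
\]
satisfies $\#A''\gg\#A'\gtrsim\#A/r$.

The width of $Z_2$ is at most $jD\ll\kappa D$. For any $y\in Y$,
\[
\sum_{W\in\cW,\ W\subset\bG\times\{y\}}n_t(W)\deg W\le\sum_{a\in\cA_t}\deg Z_{ay}\ll U_tD ,
\]
so by (2) the width of $Z_1$ is $\lesssim\kappa D$ as well. By (2) and B\'ezout's inequality,
\[
\deg(Z_1\cap Z_2)\lesssim\frac{\kappa\Delta}{r}\cdot\kappa D .
\]
Now apply Proposition \ref{curve} to $A''\subset B_t$, with $e^{\delta t}\asymp N/(\kappa r)$ in place of $N$:
\[
\Big(\frac{\#A}r\Big)^3\lesssim\frac{\kappa^2\Delta D}{r}\cdot\kappa D\cdot\Big(\frac N{\kappa r}\Big)^2 .
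\]
The powers of $r$ cancel, leaving $(\#A)^3\lesssim\kappa\Delta D^2N^2$. Since $\kappa\lesssim N/\#A$, the theorem follows.
\end{proof}

\section{The mean value theorem}\label{s:mean}

We prove Theorem \ref{mean} by adding one prime at a time to the level.

\begin{prop}\label{one}
Let $q\ge1$ and $P\ge2$, and let $\cP$ be a set of primes in $[P,2P)$ which do not divide $q$. Then
\[
\sum_{p\in\cP}M_R(qp)\lesssim M_R(q)+N\cdot\#\cP .
\]
\end{prop}

\begin{proof}[Proof that Proposition \ref{one} implies Theorem \ref{mean}]
Let $L=(R+2)^K$, where $K$ is large enough for Proposition \ref{one} and for the bound $M_R(1)\le LN^{4/3}$. Given powers of two $P_1,\dots,P_j\ge2$, let $S_j$ be the sum of $M_R(p_1\cdots p_j)$ over distinct primes $p_i\in[P_i,2P_i)$. The proposition gives $S_j\le L(S_{j-1}+P_1\cdots P_jN)$. By induction,
\[
S_j\le L^{j+1}(N^{4/3}+2P_1\cdots P_jN).
\]
Let $\omega(q)$ be the number of prime factors of $q$. Summing over the $P_i$, we obtain
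\begin{equation}\label{sumq}
\sum_{q\le Q,\ \omega(q)=j}M_R(q)\le2L(L\log_2Q)^j\,(N^{4/3}+QN).
\end{equation}

Let $Q$ be large, and let $R\le\frac3\delta\log Q+1$ be an integer. Then $L\log_2Q\le(\log Q)^{K'}$ for a constant $K'$. Put
\[
j_0=\Big\lfloor\frac{\e\log Q}{4K'\log\log Q}\Big\rfloor .
\]
The sum of \eqref{sumq} over $j\le j_0$ is $\ll Q^{\e/3}(N^{4/3}+QN)$. There are $O(\log Q)$ values of $R$. So, apart from $O(Q^{1-\e/2})$ exceptions, each $q\in(Q/2,Q]$ with $\omega(q)\le j_0$ satisfies
\[
M_R(q)\le Q^\e(N^{4/3}/Q+N)
\]
for all these $R$. The number of $q\le Q$ with $\omega(q)>j_0$ is at most
\[
\frac{Q}{j_0!}\Big(\sum_{p\le Q}\frac1p\Big)^{j_0}=Q^{1-\e/(4K')+o(1)} .
\]
Since $M_R(q)$ increases with $R$, summing over dyadic ranges of $q$ proves the theorem for $R\le t:=\lceil\frac3\delta\log q\rceil$.

If $R>t$, then $B_R\subset B_{R-t+3C}\cdot B_t$ by the proof of Lemma \ref{cut}. The triangle inequality in $\ell^{4/3}(G_q)$ then gives
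\[
M_R(q)\ll(N/q^3)^{4/3}M_t(q)\ll q^{\e}N^{4/3}/q . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
If $P>2e^{C_0(R+2)}$, then $B_R$ injects into every $G_p$ with $p\in\cP$, and the claim is trivial. So we assume that $\log P\ll R+2$ and that $\cP$ is non-empty.

\smallskip
\noindent{\bf Step 1: Regularization.}
We have $M_R(qp)=\sum_{\g\in B_R}m_{qp}(\g)^{1/3}$. Hence there is a power of two $m$ such that the set
\[
E=\{(\g,p)\in B_R\times\cP:m\le m_{qp}(\g)<2m\}
\]
satisfies $\sum_pM_R(qp)\lesssim m^{1/3}\#E$. Similarly there is a power of two $J\le\#\cP$ such that
\[
A=\big\{\g\in B_R:J\le\#\{p:(\g,p)\in E\}<2J\big\}
\]
satisfies $\#E\lesssim J\#A$. It suffices to prove that
\begin{equation}\label{goal}
Jm^{1/3}\#A\lesssim M_R(q)+N\cdot\#\cP .
\end{equation}

Let $Y=G_q$, with base point $e$. For $y\in Y$, let $c_y$ be the number of pairs $(p,x)$ with $x\in G_p$ for which some $(\g,p)\in E$ has $\g\equiv y\bmod q$ and $\g\equiv x\bmod p$. Each such pair accounts for at least $m$ elements of $E$, so
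\begin{equation}\label{cy}
\sum_yc_y\le\frac{\#E}{m}\lesssim\frac{J\#A}{m}.
\end{equation}
From now on we consider only classes $y$ which meet $A$. For these $c_y\ge J$, and we put
\[
D_y=\lceil2(c_y/J)^{1/3}\rceil,\qquad\text{so that}\quad 8c_y/J\le D_y^3\le27c_y/J .
\]

\smallskip
\noindent{\bf Step 2: Auxiliary polynomials.}
Consider integer polynomials in the entries $g_{11},g_{12},g_{21}$, of degree less than $D_y$ in each variable. They have $D_y^3$ coefficients. Their values modulo $p$ at the $c_y$ pairs $(p,x)$ form one of at most $(2P)^{c_y}$ patterns. By the pigeonhole principle, there is a nonzero such polynomial $F_y$ with
\[
F_y(x)\equiv0\bmod p\quad\text{for all these pairs,}
\]
whose coefficients have absolute value at most $(2P)^{c_y/D_y^3}\le P^{J/4}$. The three entries are algebraically independent on $\bG$, so $F_y$ does not vanish identically on $\bG$.

Let $\g\in A$ lie in the class $y$. The integer $F_y(\g)$ is divisible by $J$ distinct primes, each at least $P$. Also
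\[
|F_y(\g)|\le P^{J/4}e^{C_1(R+2)D_y}
\]
for a constant $C_1$. Call $y$ {\it light} if $C_1(R+2)D_y\le J/2$, and {\it heavy} otherwise. If $y$ is light, then $|F_y(\g)|<P^J$, because $e^{1/2}<2^{3/4}$. Hence $F_y(\g)=0$.

\smallskip
\noindent{\bf Step 3: Heavy classes.}
Suppose that at least half of $A$ lies in heavy classes. A heavy class has $c_y\gtrsim J^4$. By \eqref{cy}, the number $h$ of heavy classes is $\lesssim\#A/(mJ^3)$. H\"older's inequality gives
\[
\tfrac12\#A\le\sum_{y\text{ heavy}}m_q(y)\le M_R(q)^{3/4}h^{1/4}.
\]
Thus $(\#A)^3\lesssim M_R(q)^3/(mJ^3)$, which implies \eqref{goal}.

\smallskip
\noindent{\bf Step 4: Light classes.}
Otherwise at least half of $A$ lies in light classes, and these have $D_y\ll J$. So there is a power of two $D$ such that the light classes with $D\le D_y<2D$ contain a subset $A_0\subset A$ with $\#A_0\gtrsim\#A$.

Let $Z\subset\bG\times Y$ be the surface whose fibre is $\{F_y=0\}$ over these classes, and is empty over all others. By Step 2, $\iota(A_0)\subset Z$. The width of $Z$ is $O(D)$, and by \eqref{cy},
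\[
D^2\deg Z\ll\sum_yD_y^3\ll\frac1J\sum_yc_y\lesssim\frac{\#A}m .
\]
Theorem \ref{zero} now gives $(\#A)^4\lesssim N^3\#A/m$, that is, $m^{1/3}\#A\lesssim N$. As $J\le\#\cP$, this implies \eqref{goal}.
\end{proof}

\section{Cayley graphs and lifting}\label{s:cayley}

\subsection{Operator norms}
An irreducible unitary representation of $G_q=\prod_{p|q}G_p$ is a tensor product $\pi=\bigotimes_p\pi_p$. We call $\pi$ {\it new} if every $\pi_p$ is nontrivial. In that case the theorem of Frobenius gives
\[
\dim\pi\ge\prod_{p|q}\frac{p-1}2\gg_\e q^{1-\e}.
\]
Define
\[
\cN_\pi(R)=\sup_{|f|\le1}\Big\|\sum_{\g\in B_R}f(\g)\pi(\g)\Big\|,
\]
where $f$ runs over complex functions on $B_R$. The next lemma is a form of the multiplicity argument of \cite{SX}.

\begin{lem}\label{norm}
If $\pi$ is new, then $\cN_\pi(R)\ll_\e M_R(q)^{3/4}q^{1/2+\e}$. Consequently, given $\e>0$, for almost all $q$ and all new $\pi$,
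\begin{equation}\label{key}
\cN_\pi(R)\ll q^{11/4+\e}\qquad\text{whenever } e^{\delta R}\asymp q^3 .
\end{equation}
\end{lem}

\begin{proof}
Let $\phi(x)=\langle\pi(x)u,v\rangle$ for unit vectors $u,v$. By Schur orthogonality,
\[
\sum_x|\phi(x)|^4\le\sum_x|\phi(x)|^2=\frac{\#G_q}{\dim\pi}\ll q^{2+\e}.
\]
For $|f|\le1$, H\"older's inequality gives
\[
\Big|\sum_\g f(\g)\phi(\g)\Big|\le\sum_xm_q(x)|\phi(x)|\le M_R(q)^{3/4}\Big(\sum_x|\phi(x)|^4\Big)^{1/4}.
\]
This is the first claim. The second follows from Theorem \ref{mean}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cayley}]
Take $\ell$ to be the word length. Let $\lambda$ be an eigenvalue of the adjacency operator in a nontrivial irreducible representation $\pi$ of $G_p$. We may assume that $|\lambda|=z+z'$, where $zz'=d$ and $z>\sqrt d$.

The sum of $\pi(\g)$ over all words of length $n$ acts on the eigenvector by a scalar $\sigma_n(\lambda)$. The usual recursion on the tree gives
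\[
\sum_{n\ge0}\sigma_n(\lambda)x^n=\frac{1-x^2}{1-\lambda x+dx^2}.
\]
Put $h_n=\sum_{i=0}^nz^iz'^{\,n-i}$. Then, for $n\ge2$,
\[
|\sigma_n(\lambda)|=h_n-h_{n-2}=z^n+z'^{\,n}+(d-1)h_{n-2}\ge z^n .
\]
Choose $n$ with $d^n\asymp p^3$. By \eqref{key}, $z^n\ll p^{11/4+\e}$ for almost all $p$. Hence $z\le d^{11/12+\e}$ once $p$ is large. Since $z+d/z$ increases for $z\ge\sqrt d$, the theorem follows on renaming $\e$.
\end{proof}

\subsection{Lifting}

\begin{proof}[Proof of Corollary \ref{lift}]
Take $\ell$ to be the displacement, so that $\|\g\|^2\asymp e^{\ell(\g)}$. Let $\eta>0$ be small, let $e^{\delta R}=q^3$, and let $S$ be the image of $B_R$ in $G_q$. By H\"older's inequality, $\#B_R\le(\#S)^{1/4}M_R(q)^{3/4}$. So Theorem \ref{mean} gives $\#S\gg q^{3-3\eta}$ for almost all $q$.

By \cite{BGS1}, for a suitable $q_0$ and all $q$ coprime to it, the lazy random walk on $G_q$ defined by the generators has norm at most $\lambda_0<1$ on functions of mean zero. Here $\lambda_0$ does not depend on $q$. Let $S'$ be the set of elements at graph distance greater than $n$ from $S$. The walk cannot pass from $S$ to $S'$ in $n$ steps, and so
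\[
\#S\cdot\#S'\le\lambda_0^{2n}(\#G_q)^2 .
\]
Take the least $n$ with $\lambda_0^{2n}\le q^{-4\eta}$. Then $\#S'\ll q^{3-\eta}$. Every element outside $S'$ has a lift with $\ell(\g)\le R+O(\eta\log q+1)$. It remains to choose $\eta$ small in terms of $\e$.
\end{proof}

\section{Zero-free regions for the Selberg zeta functions}\label{s:zeta}

In this section $\G$ is convex cocompact, $\ell$ is the displacement, and $(q,q_0)=1$.

\subsection{Transfer operators}
We recall some standard facts; see \cite[Chapter 15]{Bo}. Let $g_1,\dots,g_{2k}$ be the Schottky generators and their inverses, with $g_{\bar j}=g_j^{-1}$. After a change of coordinates on $\bH^2$, there are disjoint closed discs $\mathcal D_1,\dots,\mathcal D_{2k}\subset\C$, centred on $\R$, such that $g_j$ maps the exterior of $\mathcal D_{\bar j}$ onto the interior of $\mathcal D_j$. The limit set $\Lambda$ lies in the interior of their union and meets each of them.

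Suppose that the rightmost letter of $\g$ is $g_j$, and that $z\in\mathcal D_i$ with $i\ne\bar j$. Then $\g'(z)$ is a positive multiple of $(z-\g^{-1}\infty)^{-2}$, where $\g^{-1}\infty\in\mathcal D_{\bar j}\cap\R$, and
\begin{equation}\label{dist}
|\g'(z)|\asymp e^{-\ell(\g)},\qquad|\arg\g'(z)|\ll|\Im z| .
\end{equation}

For a finite dimensional unitary representation $\pi$ of $\G$, the operator
\[
\cL_{s,\pi}F(z)=\sum_{j\ne\bar i}g_j'(z)^s\,\pi(g_j)^{-1}F(g_jz),\qquad z\in\mathcal D_i,
\]
is of trace class on the space of square integrable holomorphic functions on the interiors of the discs, with values in the space of $\pi$. The Selberg zeta function of $X(q)$ factors as
\[
Z_q(s)=\prod_{\pi}\det(1-\cL_{s,\pi})^{\dim\pi},
\]
where $\pi$ runs over the irreducible representations of $G_q$ \cite{JN,FP,MN}. In the half plane $\Re s>0$, the zeros of $Z_q$ are the resonances of $X(q)$, with multiplicity \cite{PP,Bo}. There are none with $\Re s>\delta$.

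A representation that is not new factors through $G_d$ for a proper divisor $d$ of $q$. Accordingly, the {\it new resonances} in $\Re s>0$ are by definition the zeros of the factors with $\pi$ new.

\begin{lem}\label{res}
There are constants $R_0,C_2$, depending only on $\G$, with the following property. If $\det(1-\cL_{s,\pi})=0$ and $0<\Re s\le\delta$, then for all $R\ge R_0$,
\[
e^{R\,\Re s}\ll(1+|\Im s|)\,\cN_\pi(R+C_2).
\]
\end{lem}

\begin{proof}
Choose $F\ne0$ with $\cL_{s,\pi}F=F$. Substitute this equation into itself repeatedly, stopping each word as soon as its length $\ell$ exceeds $R$. For $z\in\mathcal D_i$ we obtain
\begin{equation}\label{iter}
F(z)=\sum_{\g\in\mathcal S_i}\g'(z)^s\,\pi(\g)^{-1}F(\g z).
\end{equation}
Here $\mathcal S_i$ is a set of reduced words with $R<\ell(\g)\le R+C_2$, none of which has rightmost letter $g_{\bar i}$.

Let $h=h_0/(1+|\Im s|)$, and let $\Omega$ be the closed $h$-neighbourhood of $\Lambda$ in $\C$. The constant $h_0$ is chosen so that $\Omega$ lies in the interior of the discs. Put $\|F\|=\max_\Omega|F|$, which is positive since $F$ is holomorphic and nonzero.

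Choose $O(1/h)$ points $\xi_\nu\in\Lambda$ such that every point of $\Lambda$ is within $h/4$ of one of them. By Cauchy's estimates,
\[
F(\zeta)=\sum_{n\ge0}\Big(\frac{\zeta-\xi_\nu}h\Big)^nv_{\nu,n}\quad\text{for }|\zeta-\xi_\nu|<h,\qquad\text{with }|v_{\nu,n}|\le\|F\| .
\]

Fix $z\in\Omega\cap\mathcal D_i$. For $\g\in\mathcal S_i$, the bounds \eqref{dist} give $|\g'(z)^s|\ll e^{-R\,\Re s}$. If $R_0$ is large, they also show that $\g z$ is within $h/4$ of $\Lambda$. We can therefore choose an index $\nu(\g)$ with $|\g z-\xi_{\nu(\g)}|\le h/2$. Then \eqref{iter} becomes
\[
F(z)=\sum_\nu\sum_{n\ge0}\Bigg(\sum_{\g\in\mathcal S_i,\ \nu(\g)=\nu}\g'(z)^s\Big(\frac{\g z-\xi_\nu}h\Big)^n\pi(\g)^{-1}\Bigg)v_{\nu,n}.
\]
Passing to adjoints, we see that the operator in large parentheses has norm $\ll2^{-n}e^{-R\,\Re s}\cN_\pi(R+C_2)$. Summing over $n$ and $\nu$, and taking the maximum over $z$, gives
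\[
\|F\|\ll h^{-1}e^{-R\,\Re s}\cN_\pi(R+C_2)\,\|F\| . \qedhere
\]
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Let $q$ be a large level satisfying \eqref{key}, and let $s$ be a new resonance with $\Re s>0$. Apply Lemma \ref{res} with $e^{\delta R}=q^3$. We get
\[
q^{3\Re s/\delta}\ll(1+|\Im s|)\,q^{11/4+\e}.
\]
Taking logarithms gives the stated inequality for all large $q$ satisfying \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
Let $\cP$ be the set of primes in $[P,2P)$ with the stated property, and let $n=\#\cP$. We may assume that $n$ is large. Choose $R$ with $N=e^{\delta R}=n^3$, so that $R\ll\log P$.

By Proposition \ref{one} with $q=1$, some $p\in\cP$ satisfies
\[
M_{R+C_2}(p)\lesssim N^{4/3}/n+N\ll n^3 .
\]
For this $p$, Lemmas \ref{res} and \ref{norm} give
\[
n^{3\sigma/\delta}\ll_{H,\e} n^{9/4}P^{1/2+\e}.
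\]
Since $3\sigma/\delta-\frac94>\frac12$, it follows that $n\ll P^{\frac{2\delta}{12\sigma-9\delta}+2\e}$. Summing over the powers of two $P\le Q$ completes the proof.
\end{proof}

\begin{thebibliography}{BGS2}

\bibitem[BB]{BB} O. Becker and E. Breuillard, {\it Uniform expansion in finite groups of Lie type}, arXiv:2608.00755.

\bibitem[Bo]{Bo} D. Borthwick, {\it Spectral theory of infinite-area hyperbolic surfaces}, 2nd ed., Birkh\"auser, 2016.

\bibitem[BG]{BG} J. Bourgain and A. Gamburd, {\it Uniform expansion bounds for Cayley graphs of $\SL_2(\mathbb F_p)$}, Ann. of Math. 167 (2008).

\bibitem[BGS1]{BGS1} J. Bourgain, A. Gamburd and P. Sarnak, {\it Affine linear sieve, expanders, and sum-product}, Invent. Math. 179 (2010).

\bibitem[BGS2]{BGS2} J. Bourgain, A. Gamburd and P. Sarnak, {\it Generalization of Selberg's $\frac3{16}$ theorem and affine sieve}, Acta Math. 207 (2011).

\bibitem[BrG]{BrG} E. Breuillard and A. Gamburd, {\it Strong uniform expansion in $\SL(2,p)$}, Geom. Funct. Anal. 20 (2010).

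\bibitem[Bu]{Bu} J. Button, {\it All Fuchsian Schottky groups are classical Schottky groups}, Geom. Topol. Monogr. 1 (1998).

\bibitem[CM]{CM} I. Calder\'on and M. Magee, {\it Explicit spectral gap for Schottky subgroups of $\SL(2,\Z)$}, J. Eur. Math. Soc.

\bibitem[EV]{EV} S. Eberhard and P. Varj\'u, {\it Mixing time of the Chung--Diaconis--Graham random process}, Probab. Theory Related Fields 179 (2021).

\bibitem[FP]{FP} K. Fedosova and A. Pohl, {\it Meromorphic continuation of Selberg zeta functions with twists having non-expanding cusp monodromy}, Selecta Math. 26 (2020).

\bibitem[Ga]{Ga} A. Gamburd, {\it On the spectral gap for infinite index ``congruence'' subgroups of $\SL_2(\Z)$}, Israel J. Math. 127 (2002).

\bibitem[GK]{GK} L. Guth and N. Katz, {\it Algebraic methods in discrete analogs of the Kakeya problem}, Adv. Math. 225 (2010).

\bibitem[Ha]{Ha} U. Haagerup, {\it An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).

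\bibitem[He]{He} J. Heintz, {\it Definability and fast quantifier elimination in algebraically closed fields}, Theoret. Comput. Sci. 24 (1983).

\bibitem[HV]{HV} H. Helfgott and A. Venkatesh, {\it How small must ill-distributed sets be?}, in Analytic number theory, Cambridge Univ. Press, 2009.

\bibitem[JN]{JN} D. Jakobson and F. Naud, {\it Resonances and density bounds for convex co-compact congruence subgroups of $\SL_2(\Z)$}, Israel J. Math. 213 (2016).

\bibitem[Ko]{Ko} E. Kowalski, {\it Explicit growth and expansion for $\SL_2$}, Int. Math. Res. Not. (2013).

\bibitem[LP]{LP} M. Larsen and R. Pink, {\it Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).

\bibitem[Lu]{Lu} C. Lutsko, {\it Exceptional eigenvalue density for thin groups}, arXiv:2608.18236.

\bibitem[MN]{MN} M. Magee and F. Naud, {\it Explicit spectral gaps for random covers of Riemann surfaces}, Publ. Math. IH\'ES 132 (2020).

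\bibitem[MW]{MW} D. Masser and G. W\"ustholz, {\it Zero estimates on group varieties I}, Invent. Math. 64 (1981).

\bibitem[OW]{OW} H. Oh and D. Winter, {\it Uniform exponential mixing and resonance free regions for convex cocompact congruence subgroups of $\SL_2(\Z)$}, J. Amer. Math. Soc. 29 (2016).

\bibitem[PP]{PP} S. Patterson and P. Perry, {\it The divisor of Selberg's zeta function for Kleinian groups}, Duke Math. J. 106 (2001).

\bibitem[Ph]{Ph} P. Philippon, {\it Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986).

\bibitem[Sa]{Sa} P. Sarnak, {\it Letter to Scott Aaronson and Andy Pollington on the Solovay--Kitaev theorem and golden gates}, 2015.

\bibitem[SX]{SX} P. Sarnak and X. Xue, {\it Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).

\bibitem[So]{So} L. Soares, {\it Improved spectral gap for Hecke congruence covers of arithmetic Schottky surfaces}, preprint.

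\bibitem[Su]{Su} D. Sullivan, {\it The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).

\bibitem[Wa]{Wa} M. Walsh, {\it The algebraicity of ill-distributed sets}, Geom. Funct. Anal. 24 (2014).

\end{thebibliography}

\end{document}
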